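\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\numberwithin{equation}{section}

\begin{document}

\title[Liouville theorem at the Sobolev exponent]{A Liouville theorem and universal bounds\\ for the heat equation with critical Sobolev growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the bounded nonnegative entire solutions of $u_t-\Delta u=u^{(n+2)/(n-2)}$ in dimensions $n\ge7$. Such a solution is zero, an Aubin--Talenti bubble, or the orbit connecting a bubble to zero. No symmetry, decay or energy bound is assumed.

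We deduce that all global nonnegative solutions of the Cauchy problem satisfy $\|u(t)\|_\infty\le C(n)\|u(0)\|_\infty$. In particular, they cannot blow up in infinite time. The proof combines energy estimates with the amenability of a graph which records the interactions of possibly infinitely many bubbles.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with nonnegative classical solutions of
\begin{equation}\label{eq}
u_t-\Delta u=u^p,\qquad x\in\R^n,
\end{equation}
when $p$ is the Sobolev exponent $p_S=(n+2)/(n-2)$. A solution is called entire if it is defined for all $t\in\R$, and ancient if it is defined for all $t\le0$.

Let us first recall the subcritical case. If $1<p<p_S$, then \eqref{eq} has no positive entire solutions, by a theorem of Quittner \cite{Q21}. This yields universal singularity and decay estimates \cite{PQS}. Quittner and Souplet \cite{QS} extended both results to equations and gradient systems without scale invariance. Their method derives the parabolic Liouville theorem from the elliptic one. It needs a subcritical limiting nonlinearity, because it uses the fact that small scales carry more energy than large ones.

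If $p=p_S$, then the energy is scale invariant and positive steady states exist. The elliptic Liouville theorem is replaced by the theorem of Caffarelli, Gidas and Spruck \cite{CGS}: the positive steady states are the bubbles
$$
W_b(x)=\lambda^{-\frac{n-2}2}W\Bigl(\frac{x-\xi}\lambda\Bigr),\quad b=(\xi,\lambda),\qquad
W(x)=\Bigl(1+\frac{|x|^2}{n(n-2)}\Bigr)^{-\frac{n-2}2}.
$$
In addition, Fila and Yanagida \cite{FY} found a bounded positive entire solution $W^-$ which converges uniformly to $W$ as $t\to-\infty$ and to $0$ as $t\to\infty$. We prove the parabolic counterpart of \cite{CGS} for $n\ge7$: up to symmetries, $W$ and $W^-$ are the only bounded positive entire solutions (Theorem~\ref{thm1}). A universal bound for global solutions follows (Theorem~\ref{thm3}).

The closest earlier results also concern $n\ge7$. Collot, Merle and Rapha\"el \cite{CMR} classified the ancient solutions which stay close to the bubbles in $\dot H^1$. Kim and Merle \cite{KM1,KM2} classified the dynamics of radial $\dot H^1$-bounded solutions and obtained rigidity results for finitely many bubbles without symmetry. Wang and Wei \cite{WW} proved that finite time blow-up of nonnegative solutions is of type~I. For radial entire solutions with $p>p_S$, see \cite{PQ}.

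In the critical problems just mentioned, the number of bubbles is bounded, either by assumption or, locally, by a monotonicity formula and the initial data. No such bound is available for an entire solution which is merely bounded. It might contain infinitely many bubbles, which wait for a long time and then collide, creating new bubbles at smaller scales. Excluding this is the main part of our proof.

\begin{remark}
Several ingredients are known. The modulation analysis near one bubble and the identification of the unstable orbit follow the pattern of \cite{CMR}. The favourable sign of the interaction between positive bubbles is familiar from the Yamabe problem and is central in \cite{WW}. The $L^q$ estimate in Lemma~\ref{lemV} is of Fefferman--Phong type, and we prove it by the method of \cite{CF}; see \cite{Kr} for a parabolic version. The decomposition into blocks, the amenability argument and its use in the energy estimate (Steps~5--7 below) appear to be new.
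\end{remark}

\section{Liouville-type theorems}

From now on $n\ge7$ and $p=p_S$. By the symmetries of \eqref{eq} we mean translations in $x$ and $t$ and the scaling $u\mapsto\lambda^{a}u(\lambda x,\lambda^2t)$, where $a:=(n-2)/2$.

\begin{theorem}\label{thm1}
Let $u$ be a bounded nonnegative solution of \eqref{eq} in $\R^n\times\R$. Then, up to symmetries, $u$ equals $0$, $W$ or $W^-$.
\end{theorem}

We shall need a version for ancient solutions. The operator $\cL_b:=\Delta+pW_b^{p-1}$ in $L^2(\R^n)$ has spectrum $(-\infty,0]\cup\{\mu\lambda^{-2}\}$, where $\mu>0$. The positive eigenvalue is simple. Its normalized eigenfunction $Y_b$ is positive and decays exponentially. We write $\cL$ and $Y$ if $W_b=W$, and we set
$$E(\psi):=\int\Bigl(\frac12|\nabla\psi|^2-\frac{\psi^{p+1}}{p+1}\Bigr).$$
A nonnegative solution is called \emph{admissible} if, at every time $t$,
\begin{align}
&e^{\tau\Delta}u(t)\le((p-1)\tau)^{-a/2}&&\text{for all }\tau>0,\label{A1}\\
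&E(\psi)\ge0&&\text{for all }\psi\in H^1\text{ with }0\le\psi\le u(t),\label{A2}\\
&\textstyle\int(u(t)-W_b)Y_b\le0&&\text{for all }b.\label{A3}
\end{align}

\begin{theorem}\label{thm2}
Let $u$ be a bounded admissible solution of \eqref{eq} in $\R^n\times(-\infty,0]$. Then, up to symmetries, $u$ is a restriction of $0$, $W$ or $W^-$.
\end{theorem}

\begin{remark}\label{rem}
(i) A nonnegative solution which is global forward in time and bounded on compact time intervals is admissible. Indeed, \eqref{A1} is the classical necessary condition for global existence. Property \eqref{A2} follows by comparison, since data of negative energy lead to blow-up. See \cite{QS19} for both facts. By convexity, the integral $y(t)$ in \eqref{A3} satisfies $y'\ge\mu\lambda^{-2}y$. It is bounded because of \eqref{A1}, so $y\le0$. Hence Theorem~\ref{thm1} follows from Theorem~\ref{thm2} and forward uniqueness.

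(ii) Admissibility is preserved by the symmetries and by bounded, locally uniform convergence. For \eqref{A2}, approximate $\psi$ by $(\zeta\psi-\eps)_+$, where $\zeta$ is a cut-off function.
\end{remark}

\section{Universal estimates}

\begin{theorem}\label{thm3}
There exists $C=C(n)$ such that every global solution of \eqref{eq} with initial data $0\le u_0\in L^\infty(\R^n)$ satisfies
$$\|u(t)\|_\infty\le C\|u_0\|_\infty\qquad\text{for all }t>0.$$
\end{theorem}

A priori bounds of global solutions are classical for $p<p_S$, see \cite{Gi,QS19}. For $p=p_S$ and radial data with power decay, Fila and King \cite{FK} predicted that positive solutions can grow up only if $n\le4$. Theorem~\ref{thm3} excludes grow-up for $n\ge7$ and all bounded nonnegative data. Our proofs do not cover $3\le n\le6$, and they give no explicit value of $C(n)$.

\section{Examples}

The following known solutions show the role of our assumptions.

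\begin{example}
If $p$ is slightly larger than $p_S$, then there is a bounded positive entire solution which tends to zero uniformly as $t\to\pm\infty$ \cite{FY}. Hence Theorem~\ref{thm3} fails for such $p$. By Theorem~\ref{thm1}, these homoclinic solutions disappear at $p=p_S$.
\end{example}

\begin{example}
The spatially constant solutions show that admissibility cannot be omitted in Theorem~\ref{thm2}. There also exist positive ancient solutions which are unbounded as $t\to-\infty$ and form towers of bubbles \cite{SWZ}.
\end{example}

\begin{example}
Let $p=p_S$. Global unbounded solutions exist if $n\ge7$ and $u$ may change sign \cite{dPMW2}. Positive ones exist for the Dirichlet problem in bounded domains \cite{CdPM}, and for the Cauchy problem with $n=3$ \cite{dPMW1} or $n=4$ \cite{WZZ}.
\end{example}

\section{Proof of Theorem~\ref{thm2}}

Assume $u\not\equiv0$, so that $u>0$. Unless other dependence is indicated, $C$ and $c$ are positive constants depending only on $n$. The constants $\eta,d_0,R_0,C_0,\delta_0$ will be fixed in this order, and they also depend only on $n$.

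\medskip
{\bf Step 1: Notation and initial estimates.}
Notice that $a>2$, $p<2$ and $n-a=ap=a+2$. Set
$$\theta:=1/a,\qquad q:=1+1/(n+2),\qquad\text{so that}\quad pq=p+\theta/2.$$
For $X=(x,t)$ let $Q_R(X):=B_R(x)\times(t-R^2,t]$, and let $Q_R:=Q_R(0,0)$. Denote the heat potential by $Gg(t):=\int_{-\infty}^te^{(t-s)\Delta}g(s)\,ds$. Assumption \eqref{A1} and the variation-of-constants formula give
\begin{equation}\label{mass}
u=G(u^p),\qquad\int_{B_R(x)}u(t)+\iint_{Q_R(X)}u^p\le CR^{n-a}.
\end{equation}
The heat kernel is bounded by $C(|x|+\sqrt t)^{-n}$. Summing over dyadic cylinders, and then choosing $R=\sigma^{-\theta}$, we obtain
\begin{equation}\label{far}
G(u^p1_{Q_R(X)^c})(X)\le CR^{-a},\qquad G(\min(u,\sigma)^p)\le C\sigma.
\end{equation}
We also use the weak Harnack inequality \cite{Tr}. If $\phi\ge0$ is supercaloric in $\R^n\times(t-2,t+3)$, then
\begin{equation}\label{WH}
\|\phi\|_{L^{1+1/n}(B_A\times(t-1,t))}\le C(A)\inf_{B_1\times(t+1,t+2)}\phi.
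\end{equation}

We regard $b=(\xi,\lambda)$ as a point of the upper half-space $\HH$ with the hyperbolic distance $d$, and set $b_0:=(0,1)$. To \emph{normalize} $b$ means to translate and rescale so that $b$ becomes $b_0$. We have $W_b\le e^{Cd(b,b')}W_{b'}$. The function
$$b\mapsto\int W_b^pW_{b'}=\|\nabla W\|_2^2-\tfrac12\|\nabla(W_b-W_{b'})\|_2^2$$
has a nondegenerate maximum at $b'$ and tends to zero as $d(b,b')\to\infty$. Define the scale invariant quantities
\begin{gather*}
\cU(b,t):=\int W_b^p\,u(t),\qquad D(b,t):=\int W_b^p\,|u(t)-W_b|,\\
\pi(b,b'):=(\lambda/\varrho)^a(\lambda'/\varrho)^{n-a},\qquad\text{where }\ \varrho=\varrho(b,b'):=\lambda+\lambda'+|\xi-\xi'|.
\end{gather*}
Let $\eta>0$ be small. We call $(b,t)$ \emph{significant} if $\cU(b,t)\ge\eta$. Since $u$ is bounded, the scales $\lambda$ of significant points are bounded away from zero. Set
$$b_X:=(x,u(X)^{-\theta}),\qquad\cC:=\{X:\cU(b_X,t)\ge2\eta\},\qquad V:=u^{p-1}1_{\cC^c},$$
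with $V:=0$ for $t>0$. We call $\cC$ the \emph{core}.

\medskip
{\bf Step 2: The plan of the proof.}
Outside the core the nonlinearity is a small perturbation (Step~3). A bubble is forced to spread by the rest of the solution, unless it contains much smaller concentrations (Step~4). We cover the significant points by blocks and show that a block can spend only a limited time near other blocks (Step~5). Since the scales are bounded below, some finite family of blocks then receives almost nothing from the remaining ones (Step~6). An energy estimate shows that such a family cannot sustain itself (Step~7). Hence the remote past contains just one bubble, and $u$ can be identified (Step~8).

\medskip
{\bf Step 3: Estimates outside the core.}

\begin{lemma}\label{lemV}
If $\eta$ is small enough, then $G(Vu^{1-\theta})\le\frac18u^{1-\theta}$, and $\|VGg\|_q\le\frac18\|g\|_q$ for all $g\in L^q(\R^{n+1})$.
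\end{lemma}

\begin{proof}
Let $N_A:=\{X\in Q_A\setminus\cC:A^{-3}\le u\le A\}$. If a time slice of $N_A$ is nonempty, then $\int_{B_A}u\le C(A)\eta$ at that time. Hence $|N_A|\le C(A)\eta$.

By invariance, it suffices to prove the first inequality at the origin, assuming $u(0,0)=1$. We have $Vu^{1-\theta}\le u^{p-\theta}$. By \eqref{mass} and H\"older's inequality, the complement of $Q_A$ contributes at most $CA^{1-a}$. The subsets $\{u<A^{-3}\}$ and $\{u>A\}$ of $Q_A$ contribute at most $A^{-1}$ and $A^{-\theta}$. The contribution of $N_A$ tends to zero with $\eta$. We choose $A$ large and then $\eta$ small.

The same splitting gives $\iint_{Q_r(X)}V^{3/2}\le\nu^{3/2}r^{n-1}$ for all $r$ and $X$, where $\nu\to0$ as $\eta\to0$. Let $\mathcal M$ be the parabolic maximal operator and $\bar V:=(\mathcal MV^{3/2})^{2/3}\ge V$. Fix $1<s<3/2$. Then $\mathcal M(\bar V^s)\le C\bar V^s$ by the Coifman--Rochberg lemma \cite{CR}. By the weak $(1,1)$ inequality, the averages of $\bar V^s$ over cylinders of radius $r$ are at most $C\nu^sr^{-2s}$. Splitting the kernel at the distance $r=(\nu/\bar V)^{1/2}$, we get
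$$G(\bar V^s)+G^*(\bar V^s)\le C(r^2\bar V^s+\nu^sr^{2-2s})\le C\nu\bar V^{s-1},$$
where $G^*$ is the adjoint of $G$. We use this with $s=q$ and with $s=1+q(q-1)$. For $g\ge0$, H\"older's inequality yields
$$\iint(\bar VGg)^q\le C\nu^{q-1}\iint\bar V^{1+q(q-1)}G\bigl(g^q\bar V^{-q(q-1)}\bigr)\le C\nu^q\iint g^q.\qedhere$$
\end{proof}

\begin{lemma}\label{lemH}
If $\eta$ is small enough, then the following assertions are true. The cylinders may have any common top point.

{\rm(i)} Let $H=Gg$ with $0\le g\le u^p$. Let $\sigma\ge0$, $S\subset Q_{2R}$, and assume $g\le pVH+\min(u,\sigma)^p+u^p1_S$ in $Q_{2R}$. Then
$$H\le C(\sigma^\theta+R^{-1})u^{1-\theta}+Gg_1\quad\text{in }Q_R,$$
where $g_1\ge0$ and $\|g_1\|_q\le2\|u^p1_S\|_q$.

{\rm(ii)} There exists $C_*\ge1$ such that, for $\sigma\ge R^{-a}$,
$$\iint_{Q_R\cap\{u>C_*\sigma\}}u^{pq}\le C\iint_{Q_{2R}\cap\,\cC\cap\{u>\sigma\}}u^{pq}.$$

{\rm(iii)} If $d(b_X,b_0)\le A$ for all $X\in\cC$, then $u\le C(A)W$.
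\end{lemma}

\begin{proof}
(i) Let $g_1:=\sum_{j\ge0}(pVG)^j(u^p1_S)$, $H_1:=(H-Gg_1)_+$ and $\rho(X):=2R-\max(|x|,|t|^{1/2})$. By \eqref{far},
$$H_1(X)\le pG\bigl(1_{Q_{\rho/2}(X)}VH_1\bigr)(X)+C\sigma+C\rho^{-a},\qquad X\in Q_{2R}.$$
Since $H_1\le u$, the last two terms may be replaced by $C(\sigma^\theta+\rho^{-1})u^{1-\theta}$. The supremum $N$ of $H_1/((\sigma^\theta+\rho^{-1})u^{1-\theta})$ over $Q_{2R}$ is finite because $u$ is bounded. Lemma~\ref{lemV} gives $N\le N/2+C$, with $C$ independent of $\eta$.

(ii) Apply (i) with $H=u$ and $S=Q_{2R}\cap\cC\cap\{u>\sigma\}$. At points of $Q_R$ where $u>C_*\sigma$, with $C_*$ large, we obtain $u\le2Gg_1$. Hence $u^p\le u^p1_S+2VGg_1$ there, and we use Lemma~\ref{lemV}.

(iii) By (i) with $H=u$ and $S=\emptyset$, we have $u\le C(A)$ everywhere and $u\le C|x|^{-a}$ for $|x|\ge C(A)$. Thus $|\nabla u|\le C|x|^{-a-1}$ for $|x|\ge C(A)$. If $u(X)\ge|x|^{-a}$ at such a point, then $\cU(b_X,t)\ge c$, with $c$ independent of $\eta$. This is impossible if $2\eta\le c$. Hence $u^{p-1}\le|x|^{-2}$ for $|x|\ge C(A)$.

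The function $\Psi=C(A)|x|^{5/2-n}+\eps|x|^{-1/2}$ satisfies $-\Delta\Psi\ge2|x|^{-2}\Psi$. It dominates $u$ on the boundary of this exterior region and near spatial infinity. If $\sup u/\Psi>1$ in the region, then a limit of time translates of $u$ attains this supremum at an interior point, which is impossible. Letting $\eps\to0$, we get $u\le C(A)(1+|x|)^{5/2-n}$. Since $p(n-5/2)>n$, the identity $u=G(u^p)$ gives the assertion.
\end{proof}

We now fix $\eta<\frac12\int W^{p+1}$ as in these lemmas. We then fix $d_0\ge1$ such that $\int W_b^pW_{b'}\le\eta/4$ whenever $d(b,b')\ge d_0$.

\medskip
{\bf Step 4: The motion of one bubble.}
Set $Z_0:=\lambda\partial_\lambda W_b$ and $Z_i:=\partial_{\xi_i}W_b$ for $1\le i\le n$. The ratio $Z_0/W_b$ increases with $|x-\xi|$ from $-a$ to $a$, and $\int pW_b^{p-1}Z_0=a\int W_b^p$. Hence, for suitable $R_1,c_1>0$, the function
$$\psi_b:=W_b^{p-1}(pZ_0-c_1W_b)1_{B_{R_1\lambda}(\xi)}$$
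has positive integral and changes sign once in the radial variable, from negative to positive. We claim that there exists $R_0\ge1$ such that
\begin{equation}\label{pos}
e^{s\Delta}\psi_b(x)\ge0\quad\text{if }d(b,b_0)\le2\text{ and }(x,s)\notin B_{R_0}\times[0,R_0^2].
\end{equation}
It suffices to consider $b=b_0$. The mean of $e^{-|x-y|^2/4s}$ over $|y|=\rho$ is proportional to $e^{-\rho^2/4s}\Phi(|x|\rho/2s)$, where $\Phi'(\tau)/\Phi(\tau)\ge c\min(\tau,1)$. If $s$ is large, then $e^{-|y|^2/4s}\psi_b$ still has positive integral, and $\Phi$ is increasing. If $s$ is bounded and $|x|$ is large, then the whole mean is increasing for $\rho\in[0,R_1]$. In both cases \eqref{pos} follows.

Let $\sigma_0:=e^{a(3d_0+6)}$. Fix $C_0$ larger than the constant $C(d_0+1)$ of Lemma~\ref{lemH}(iii) and so large that
\begin{gather*}
C_0W\ge2W_b\ \text{ if }d(b,b_0)\le2,\qquad C_0W\ge C_*\sigma_0\ \text{ in }B_{R_0},\\
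C_0W(\xi)\ge\lambda^{-a}\ \text{ if }d((\xi,\lambda),b_0)\le d_0+1.
\end{gather*}
For an interval $I=[t_0,t_1]\subset(-\infty,0]$ define
\begin{equation}\label{def}
\begin{gathered}
g:=\min(u,C_0W)^p1_I(t),\qquad\iota:=\int_I\int_{B_{R_0}}(u^p-g),\\
\varphi(t):=\int W^p\min\bigl((u-Gg)(t),W\bigr).
\end{gathered}
\end{equation}
The function $u-Gg$ is nonnegative and supercaloric. Lemma~\ref{lemH}(ii) implies
\begin{equation}\label{iota}
\iota\le C\iint_{S}u^{pq},\qquad S:=\cC\cap\{u>\sigma_0\}\cap\bigl(B_{2R_0}\times[t_0-4R_0^2,t_1]\bigr).
\end{equation}

In the next lemma, $o(1)$ denotes quantities which tend to zero as $\delta\to0$, uniformly in $u$, $b$ and $I$.

\begin{lemma}\label{lemB}
Let $b=(\xi,\lambda):I\to\HH$ be continuous, with $d(b(t),b_0)\le1$ and $D(b(t),t)\le\delta$ on $I$. If $\delta$ is small enough, then:

{\rm(a)} For each fixed $A$ and all intervals $J\subset I$ of length at most $A$,
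$$\diam b(J)+\int_J\int_{B_A}|u^p-W_{b(t)}^p|=o(1).$$

{\rm(b)} $\int_I\varphi\le C(1+\iota)$.

{\rm(c)} $\log\bigl(\lambda(t_1)/\lambda(t_0)\bigr)\ge c\diam b(I)-C\iota-o(1)$.

{\rm(d)} Let $(b',t')$ be significant, where either $t'<t_0$, or $t'\in I$ and $d(b',b(t'))\ge d_0$. Let $\varrho=\varrho(b_0,b')$. Then $\varphi(t)\ge c\,\pi(b_0,b')$ for all $t\in I$ with $\varrho^2\le t-t'\le2\varrho^2$.
\end{lemma}

\begin{proof}
Let $0\le\zeta\in C_c^\infty(\R^n)$ and $[t,t']\subset J$. The equation gives
$$0\le\int_t^{t'}\!\!\int\zeta(u^p-g)=\int\zeta\,(W_{b(t')}-W_{b(t)})+o(1).$$
Two ordered bubbles coincide, since they have the same $L^{p+1}$ norm. Hence compactness gives $d(b(t),b(t'))=o(1)$, and the same identity completes the proof of (a).

Let $v$ solve $v_t-\Delta v=g$ on $I$ with $v(t_0)=\min(u(t_0),W_{b(t_0)})$. Then $0\le v\le CW$, and $\phi:=u-v\ge0$ solves $\phi_t-\Delta\phi=u^p-g$. Compare the variation-of-constants formulas for $v$ and for the steady state $W_{b(t)}$, starting at time $\max(t_0,t-A)$. By (a) and the bound $e^{A\Delta}W\le CA^{-a}$, the difference $v(t)-W_{b(t)}$ is $o(1)$ in $L^1_{\rm loc}$. By domination, it is $o(1)$ in $L^2\cap L^{p+1}$. In particular $\int W^p\phi(t)=o(1)$. Set
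$$\tilde\varphi(t):=\int W^p\min(\phi(t),W),\qquad m:=\int_I\tilde\varphi.$$

Write $v=W_{\hat b}+f$, where $\hat b(t)=(\hat\xi,\hat\lambda)$ is $o(1)$-close to $b(t)$ and $f\perp Z_0,\dots,Z_n$ in $L^2$. In the rest of this proof, $Z_i$, $Y$ and $\cL$ are taken at $\hat b$. Then
\begin{gather*}
f_t+\partial_tW_{\hat b}=\cL f+N+\chi,\qquad\chi:=g-\min(v,C_0W)^p,\\
|N|\le CW^{p-2}f^2\le C|f|^p,\qquad0\le\chi\le CW^{p-1}\min(\phi,W).
\end{gather*}
The $Z_i$ are mutually orthogonal, and $\int|N|W\le C\|\nabla f\|_2^2$. Testing with $Z_i$ gives
\begin{equation}\label{mod}
\begin{aligned}
|\hat b'|&\le C(\tilde\varphi+\|\nabla f\|_2^2),\\
\|Z_0\|_2^2\,(\log\hat\lambda)'&\ge\int\chi Z_0-C\|\nabla f\|_2^2-o(1)\tilde\varphi.
\end{aligned}
\end{equation}
The $Z_i$ span the kernel of $\cL$ in $\dot H^1$ \cite{BE}, and they belong to $L^{2n/(n+2)}$ because $n\ge7$. Therefore $-\cL$ is coercive in $\dot H^1$ on the functions orthogonal to $Y,Z_0,\dots,Z_n$. Set $y:=\int fY$ and $K:=2y^2-\|f\|_2^2$. We have
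$$\tfrac12K'=2\mu\hat\lambda^{-2}y^2-\langle\cL f,f\rangle+\langle N+\chi,2yY-f\rangle+2y\langle f,\partial_tY\rangle.$$
The sum of the first two terms is at least $c\|\nabla f\|_2^2$. Moreover, $\|\chi\|_{(p+1)/p}^2\le C\tilde\varphi^{2p/(p+1)}=o(1)\tilde\varphi$. Hence
\begin{equation}\label{K}
K'\ge c\|\nabla f\|_2^2-o(1)\tilde\varphi.
\end{equation}
Since $K=o(1)$, it follows that
\begin{equation}\label{diam}
\int_I\|\nabla f\|_2^2\le o(1)(1+m),\qquad\diam b(I)\le Cm+o(1).
\end{equation}

Next we bound $\int\chi Z_0$ from below. Outside $B:=B_{R_1\hat\lambda}(\hat\xi)$ we have $Z_0\ge cW$. There, $\chi\ge cW^{p-1}\min(\phi,W)$ at points where $|f|\le W_{\hat b}/2$, and $W^{p+1}\le CW^{p-1}f^2$ at the other points. In $B$ we have $|\chi-pW_{\hat b}^{p-1}\phi|\le C\phi\min(1,|f|+\phi)$. Consequently,
$$\int\chi Z_0\ge c\tilde\varphi+\int\psi_{\hat b}\phi-C\|\nabla f\|_2^2-C\int_B\phi\min(1,|f|+\phi).$$
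By \eqref{WH} and H\"older's inequality on unit time intervals, the time integral of the last term is $o(1)(1+m)$. (The intervals near the ends of $I$ contribute $o(1)$.) By \eqref{pos} and the variation-of-constants formula for $\phi$,
$$\int\psi_{\hat b}\,\phi(t)\ge-C\int_{t-R_0^2}^t\int_{B_{R_0}}(u^p-g)\qquad\text{for }t>t_0+R_0^2.$$
For smaller $t$ the left-hand side is $o(1)$. Thus \eqref{mod} gives
$$\log\bigl(\lambda(t_1)/\lambda(t_0)\bigr)\ge cm-C\iota-o(1).$$
With \eqref{diam}, this proves (c). It also proves (b), because $u-Gg\le\phi+Ce^{(t-t_0)\Delta}W$ and $\int_0^\infty\!\int W^pe^{s\Delta}W=\int W^2<\infty$.

To prove (d), notice that $\int W_{b'}^p\,Gg(t')\le\eta/2$. Indeed, $Gg(t')=0$ if $t'<t_0$. Otherwise $Gg\le v$, and we use $\|v(t')-W_{b(t')}\|_{p+1}=o(1)$. Hence, by \eqref{mass}, the integral of $(u-Gg)(t')$ over $B_{C\lambda'}(\xi')$ is at least $c\lambda'^{\,n-a}$. Therefore $(u-Gg)(t)\ge c\lambda'^{\,n-a}\varrho^{-n}=c\,\pi(b_0,b')$ in $B_1$.
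\end{proof}

\medskip
{\bf Step 5: Decomposition into blocks.}
Fix $\delta_0$ so small that Lemma~\ref{lemB} applies with $\delta=2\delta_0$ and that the statements of this step hold.

If $D(b,t)$ is small, then near $b$ the function $\cU(\cdot,t)$ is $C^2$-close to the corresponding function for $W_b$. Hence it has a unique critical point near $b$, and this point is nondegenerate. Two points where $D(\cdot,t)$ is small are either close or very far apart. By the implicit function theorem and Lemma~\ref{lemB}(a), each component of
$$\{(b,t):D(b,t)\le\delta_0,\ \nabla_b\,\cU(b,t)=0\}$$
is the graph of a continuous curve $b(t)$ over a closed interval. We call these graphs \emph{tubes}. Their points are significant. At a common time, distinct tubes are at distance more than $d_0$. If a tube has a finite initial time, then $D=\delta_0$ at that time.

A \emph{block} $\alpha$ consists of a point $b_\alpha=(x_\alpha,r_\alpha)\in\HH$ and a closed interval $I_\alpha$ with $|I_\alpha|\ge r_\alpha^2$. There are two kinds of blocks.

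\emph{Segments.} Start at the final time $t_1$ of a tube, set $b_\alpha:=b(t_1)$ and normalize this point. Go backward in time until $d(b(t_0),b_\alpha)=1$, or until $\iota=1$ for $I=[t_0,t_1]$. This defines a \emph{complete} segment with $I_\alpha=[t_0,t_1]$. By Lemma~\ref{lemB}(a), $|I_\alpha|\ge r_\alpha^2$. Repeat the procedure from $t_0$. If we reach the initial time of the tube, we keep the remaining piece as an incomplete segment when its length is at least $r_\alpha^2$, and we discard it otherwise.

The procedure may also end with a half-line $I_\alpha$. We call such a segment \emph{permanent}. Lemma~\ref{lemB}(b),(d) shows that it has the following property:
\begin{equation}\label{perm}
\begin{aligned}
&\text{for each $A$, if $-t$ is large enough, then no significant}\\
&\text{point $(b',t)$ satisfies $d_0\le d(b',b(t))\le A$.}
\end{aligned}
\end{equation}
In particular, there is at most one permanent segment. If it exists, we restrict $u$ to $I_\alpha$ and shift time so that $I_\alpha=(-\infty,0]$. Later we replace $u$ by $u(\cdot,\cdot-T)$ with $T>0$. We then keep the permanent segment, with the same $b_\alpha$, and construct all other blocks anew.

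\emph{Cells.} Call $(b,t)$ covered if $t\in I_\alpha$ and $d(b,b_\alpha)\le d_0+1$ for some segment $\alpha$. Fix a maximal $1$-separated subset of $\HH$. Consider pairs consisting of a point $b=(\xi,\lambda)$ of this subset and an interval $I=[-(j+1)\lambda^2,-j\lambda^2]$, $j=0,1,\dots$. Such a pair is a cell if there is an uncovered significant point $(b',t)$ with $d(b',b)\le1$ and $t\in I$. We mark one such point in each cell.

For every block $\alpha$, we define $g_\alpha$, $\iota_\alpha$ and $\varphi_\alpha$ by \eqref{def} with $I=I_\alpha$, in the variables in which $b_\alpha$ is normalized. In the original variables, $g_\alpha=\min(u,C_0W_{b_\alpha})^p1_{I_\alpha}$. By Lemma~\ref{lemB}(b), and trivially for cells,
\begin{equation}\label{m}
m_\alpha(J):=r_\alpha^{-2}\int_{J\cap I_\alpha}\varphi_\alpha\,dt\le C\qquad\text{for all }J\subset\R.
\end{equation}
The sets $\cC_\alpha:=\{X\in\cC:t\in I_\alpha,\ d(b_X,b_\alpha)\le d_0+1\}$ cover $\cC$, and
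\begin{equation}\label{core}
g_\alpha=u^p\ \text{ on }\cC_\alpha,\qquad\iint_{\cC_\alpha\cap\{t\in J\}}u^{pq}\le Cr_\alpha^{a-1/2}|I_\alpha\cap J|.
\end{equation}

For $R\ge1$ let $I_\alpha^R:=[\inf I_\alpha-R^2r_\alpha^2,\sup I_\alpha]$. If $\beta\ne\alpha$, $r_\beta\le Rr_\alpha$ and $|x_\beta-x_\alpha|\le Rr_\alpha$, set
$$k_R(\alpha,\beta):=\frac{r_\beta}{r_\alpha}\Bigl(m_\beta(I_\alpha^R)+\frac{r_\beta^{a-2}}{r_\alpha^a}\,|I_\beta\cap I_\alpha^R|\Bigr).$$
Otherwise set $k_R(\alpha,\beta):=0$. This number measures the influence of $\beta$ on $\alpha$, and it is nondecreasing in $R$. Let
$$M_R(\alpha):=\sum_\beta k_R(\alpha,\beta),\qquad\ell_\alpha:=\log r_\alpha.$$

\begin{lemma}\label{lemG}
{\rm(i)} Let $b=(\xi,\lambda)$ and let $J$ be an interval of length $\lambda^2$. At most $C$ blocks satisfy $d(b_\alpha,b)\le1$ and $I_\alpha\cap J\ne\emptyset$.

{\rm(ii)} Fix $\alpha$ and $b'$. The union of the sets $I_\alpha\cap I_\beta$ with $\beta\ne\alpha$ and $d(b_\beta,b')\le1$ can be covered by intervals of length $\varrho(b_\alpha,b')^2$ whose total length is at most $Cr_\alpha^2/\pi(b_\alpha,b')$.

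{\rm(iii)} For every $\beta$ and $s\in\R$, $\ \sum_{\alpha:\,\ell_\alpha\ge\ell_\beta+s}k_R(\alpha,\beta)\le C(R)\min(1,e^{-s})$.
\end{lemma}

\begin{proof}
Assertion (i) follows from the separation of tubes and from $|I_\alpha|\ge r_\alpha^2$.

In (ii), notice that $\varrho^2\le r_\alpha^2/\pi$ since $a>2$. So we may assume that $\alpha$ is a segment, and we may ignore the times within $C\varrho^2$ of the ends of $I_\alpha$. Let $t\in I_\alpha\cap I_\beta$ be any other time. Then $\beta$ is a cell or lies on another tube. Hence there is a significant point $(b'',t')$ with $t'\in I_\alpha$, $|t-t'|\le C\varrho^2$, $d(b'',b')\le2$ and $d(b'',b(t'))\ge d_0$. By Lemma~\ref{lemB}(d) and \eqref{m}, a $\varrho^2$-separated set of such times has at most $Cr_\alpha^2/(\varrho^2\pi)$ elements.

For (iii), consider the blocks $\alpha$ with $k_R(\alpha,\beta)>0$ and $s\le\ell_\alpha-\ell_\beta\le s+1$. They exist only if $s\ge-1-\log R$, and their points $b_\alpha$ lie in $C(R)$ unit balls. By (i), the intervals $I_\alpha^R$ have overlap at most $C(R)$. By (ii) applied to $\beta$, their union meets $I_\beta$ in a set of measure at most $C(R)e^{as}r_\beta^2$. With \eqref{m}, these blocks therefore contribute at most $C(R)e^{-s}$. We sum over $s$.
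\end{proof}

\begin{lemma}\label{lemR}
Consider a sequence of time translates $u_k$ of $u$, with blocks $\alpha_k$ and times $t_k\in I_{\alpha_k}$. Assume that $M_A(\alpha_k)$ is bounded for every $A$. Normalize $b_{\alpha_k}$ and shift $t_k$ to $0$. Then a subsequence of $u_k$ converges in $C_{\rm loc}((-\infty,0];L^1_{\rm loc})\cap L^p_{\rm loc}$. If the limit $U$ is independent of time, then it is zero or a bubble.
\end{lemma}

\begin{proof}
By \eqref{core}, for large $\sigma$ we have
\begin{equation}\label{deep}
\iint_{Q_A\cap\,\cC\cap\{u_k>\sigma\}}u_k^{pq}\le C\sigma^{-\theta/2}M_{2A}(\alpha_k).
\end{equation}
Lemma~\ref{lemH}(ii) shows that $u_k^p$ is bounded in $L^q_{\rm loc}$. The convergence follows from \eqref{mass} and interior $L^q$ estimates. By \eqref{mass}, the functions $\cU$ and $D$ converge locally uniformly.

Let $U=U(x)$. By elliptic regularity and \cite{CGS}, it suffices to prove that $U$ is locally bounded. Let $\Sigma$ be a maximal $1$-separated subset of $\{b:\int W_b^pU\ge2\eta\}$. Fix $A$. With $\sup\emptyset=0$, set
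\begin{align*}
\pi(b)&:=\sup\{\pi(b,b'):b'\in\Sigma,\ d(b,b')\ge2d_0+2\},\\
\Sigma_\rho&:=\{(\xi,\lambda)\in\Sigma:\lambda\le\rho,\ |\xi|+\sqrt\lambda\le A\}.
\end{align*}

Let $b\in\Sigma_\rho$, with $\rho$ small. For large $k$, each $t\in[-1,0]$ belongs to $I_\beta$ for a block $\beta$ with $d(b,b_\beta)\le d_0+1$. If $\beta$ is a segment, then $\varphi_\beta(t)\ge c\,\pi(b)$ by Lemma~\ref{lemB}(d). If $\beta$ is a cell, then even $\varphi_\beta(t)\ge c$, since $b$ is already significant before $I_\beta$. The bound on $M_{2A}(\alpha_k)$ therefore implies
\begin{equation}\label{sum}
\sum_{b\in\Sigma_\rho}\pi(b)/\lambda<\infty.
\end{equation}
If all the blocks $\beta$ associated with $b$ were cells, they would contribute at least $c/\lambda$ to $M_{2A}(\alpha_k)$. This is impossible for small $\rho$. Hence there exists $\check b$ with $d(b,\check b)\le d_0+2$ and $\int W_{\check b}^p|U-W_{\check b}|\le\delta_0$.

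Apply Lemma~\ref{lemB}(b),(d) to $u_k$ and the constant curve $\check b$, on an interval of length $T\lambda^2$. This gives $cT\pi(b)\le1+\iota$ for large $k$. We estimate $\iota$ by \eqref{iota}. Core points whose scales tend to zero are negligible by \eqref{deep}, and the other core points satisfy $d(b_X,\Sigma)\le2$ for large $k$. Letting $k\to\infty$ and then $T\to\infty$, we obtain
$$\pi(b)\le C\sum_{b'}(\lambda'/\lambda)^{a-1/2}.$$
The sum is over $b'\in\Sigma$ with $|\xi'-\xi|\le C\lambda$ and $\lambda'\le e^{-2d_0-2}\lambda$. These points belong to $\Sigma_\rho$ and satisfy $(\lambda'/\lambda)^a\le C\pi(b')$. For a given $b'$, only boundedly many $b$ occur at each dyadic scale. Thus
$$\sum_{b\in\Sigma_\rho}\frac{\pi(b)}\lambda\le C\sum_{b'\in\Sigma_\rho}\frac1{\lambda'}\sum_b\Bigl(\frac{\lambda'}\lambda\Bigr)^{a+1/2}\le C\sum_{b'\in\Sigma_\rho}\frac{\pi(b')^{1+\theta/2}}{\lambda'}.$$
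By \eqref{sum}, $\sup_{\Sigma_\rho}\pi\to0$ as $\rho\to0$. Hence $\pi=0$ on $\Sigma_\rho$ for small $\rho$. Then $\Sigma_\rho$ is bounded in $\HH$, so it is empty for smaller $\rho$. Now \eqref{deep} and Lemma~\ref{lemH}(ii) show that $U$ is bounded in $B_{A/4}$.
\end{proof}

\medskip
{\bf Step 6: The choice of a finite family of blocks.}
Let $\cV$ be the set of non-permanent blocks. By Lemma~\ref{lemG}(i) and the lower bound on the scales, $M_R$ is finite on $\cV$. Given $\eps\in(0,1]$, set $w_\alpha:=r_\alpha^{-\eps}$ and $w(F):=\sum_{\alpha\in F}w_\alpha$.

\begin{lemma}\label{lemF}
Assume $\cV\ne\emptyset$. For all $\eps\in(0,1]$, $R\ge1$ and $\zeta>0$, there is a finite nonempty set $F\subset\cV$ such that
$$\sum_{\alpha\in F}\ \sum_{\beta\in\cV\setminus F}\frac{w_\alpha k_R(\alpha,\beta)}{1+M_R(\alpha)}\le\zeta\,w(F).$$
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\eps,R,\zeta$. Assume that the assertion fails. Set
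$$c_{\alpha\beta}:=\frac{w_\alpha k_R(\alpha,\beta)}{1+M_R(\alpha)}+\frac{w_\beta k_R(\beta,\alpha)}{1+M_R(\beta)}.$$
Lemma~\ref{lemG}(iii) gives $\sum_\beta c_{\alpha\beta}\le C_1w_\alpha$. Consider the Markov chain $(\alpha_i)$ on $\cV$ which moves from $\alpha$ to $\beta\ne\alpha$ with probability $c_{\alpha\beta}/(2C_1w_\alpha)$, and otherwise stays at $\alpha$. Write $x_i,r_i,\ell_i,I_i$ for the data of $\alpha_i$. By the same lemma,
\begin{equation}\label{up}
\PP(\ell_{i+1}-\ell_i\ge s\mid\alpha_i)\le Ce^{-s}.
\end{equation}
The transition operator is self-adjoint and nonnegative on $\ell^2(\cV,w)$. By assumption, $\sum_{\alpha\in F,\beta\notin F}c_{\alpha\beta}\ge\zeta w(F)$ for all finite $F$. Cheeger's inequality (\cite{Do}, \cite[Chapter~6]{LP}) states that in this case the operator has norm less than one. Hence
\begin{equation}\label{gap}
\PP(\alpha_k=\beta\mid\alpha_0=\alpha)\le e^{-ck}(w_\beta/w_\alpha)^{1/2}.
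\end{equation}

The sequence $s_k:=\sup_{\alpha_0}\EE(\ell_k-\ell_0)_+$ is subadditive. Let $\bar s:=\lim s_k/k\le C$, and fix a small $\gamma\in(0,1/4)$. With probability tending to one as $k\to\infty$, uniformly in $\alpha_0$,
\begin{equation}\label{LLN}
\ell_j-\ell_i\le\bar s\,(j-i)+\gamma k/4\qquad\text{for all }0\le i\le j\le k.
\end{equation}
Indeed, choose $k_0$ with $s_{k_0}\le(\bar s+\gamma/8)k_0$. The positive parts of the increments over consecutive groups of $k_0$ steps have conditional means at most $s_{k_0}$. By \eqref{up}, they have bounded second moments. We apply Doob's maximal inequality to the associated martingale. The incomplete groups are harmless, since with high probability all single increments are at most $\sqrt k$.

Call a path $\alpha_0,\dots,\alpha_k$ \emph{tame} if it satisfies \eqref{LLN} and
\begin{equation}\label{nodrop}
\ell_j\ge\ell_i-\gamma k\qquad\text{for all }i\le j.
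\end{equation}
Set $\Gamma:=e^{\gamma k}$ and $\Lambda:=e^{\sqrt\gamma k}\ge\Gamma^2$. We claim that, for large $k$,
\begin{equation}\label{count}
\text{the tame paths starting at a given $\alpha_0$ have at most $\Lambda^C$ endpoints,}
\end{equation}
where $C$ is independent of $\gamma$.

We may delete the steps at which the path does not move. Consecutive blocks satisfy
$$|x_i-x_{i+1}|+\operatorname{dist}(I_i,I_{i+1})^{1/2}\le2R\max(r_i,r_{i+1}),\qquad\Gamma^{-1}\le r_{i+1}/r_i\le\Gamma.$$
By Lemma~\ref{lemG}(i),(ii), there are at most $\Gamma^C$ choices for $\alpha_{i+1}$, given $\alpha_i$. For $i\le j$ we have $r_i\le\Gamma r_j$ and $|x_i-x_j|\le\Gamma^2r_j$. So all points $b_{\alpha_j}$ lie in $\Gamma^C$ unit balls of $\HH$, determined by $\alpha_0$.

Call a block \emph{long} if $|I_\alpha|>\Lambda^{2n}r_\alpha^2$, and \emph{short} otherwise. Let $\alpha_j$ be long, with $j\ge1$, and let $B$ be one of the unit balls containing $b_{\alpha_j}$. Let $i<j$ be the last index such that $\alpha_i$ is long and $r_i<r_j/\Lambda$. If there is no such index, set $i=0$. Consider the measure
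$$\tau_B:=\sum_{\alpha\text{ long},\ b_\alpha\in B}|I_\alpha|^{-1}1_{I_\alpha}\,dt.$$
The intervals in this sum have bounded overlap. Hence, for any interval $J$, both the number of those contained in $J$ and the number of those meeting $J$ differ from $\tau_B(J)$ by at most $C$.

Let $i<l<j$. If $\alpha_l$ is short, then $\tau_B(I_l)\le C\Gamma^2$. The same bound holds for the gaps between consecutive intervals. If $\alpha_l$ is long, then $r_l\ge r_j/\Lambda$. In this case Lemma~\ref{lemG}(ii) gives $|I_\alpha\cap I_l|\le C\Lambda^{2n-a}r_\alpha^2<|I_\alpha|$ for all $\alpha\ne\alpha_l$ in the sum, so that $\tau_B(I_l)\le C$. Consequently, $I_j$ is at $\tau_B$-distance at most $Ck\Gamma^2$ from $\sup I_{i+1}$. Counting also the choices of $\alpha_{i+1}$ and $B$, we find at most $\Gamma^C$ choices for $\alpha_j$, given $\alpha_i$.

If $i>0$, we repeat this with $i$ in place of $j$. Each repetition divides the scale by at least $\Lambda$, so there are at most $C/\sqrt\gamma$ repetitions. Thus the tame paths visit at most $\Gamma^{C/\sqrt\gamma}=\Lambda^C$ long blocks. After the last long block, or after $\alpha_0$, there are $\Gamma^C$ choices for the next block. The remaining blocks are short and lie within a time $Ck\Gamma^2\Lambda^{2n}r_k^2$ of it. By Lemma~\ref{lemG}(i), this leaves $\Lambda^C$ choices for the endpoint. This proves \eqref{count}.

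By \eqref{gap} and \eqref{count}, the probability of a tame path is at most $e^{-ck}\Gamma\Lambda^C$. This tends to zero if $\gamma$ is small. Hence, with probability tending to one, \eqref{LLN} holds and \eqref{nodrop} fails. On this event,
$$\ell_k-\ell_0\le(\bar s-\gamma/2)k.$$
Since $(\ell_k-\ell_0)_+/k$ has bounded second moments, we get $\bar s\le(\bar s-\gamma/2)_+$, that is, $\bar s=0$. Therefore, for a fixed large $k$ and every $\alpha\in\cV$, there exists $\beta\in\cV$ with $\ell_\beta\le\ell_\alpha-\gamma k/2$. This contradicts the lower bound on the scales.
\end{proof}

\medskip
{\bf Step 7: Energy estimates.}
We prove that $\cV=\emptyset$ after $u$ is replaced by $u(\cdot,\cdot-T)$ with a suitable $T$. Assume the contrary.

\emph{(A) The family $F$.} Let $\eps$ be small. A number $R=R(\eps)\ge1/\eps$ will be chosen in (B). Given a finite set $F\subset\cV$, write $M_A=M_A^{\rm in}+M_A^{\rm out}$ according to whether $\beta\in F$ or not. From now on, $\PP$ and $\EE$ refer to a random pair $(\alpha,h)$ with law
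$$\frac1{w(F)}\sum_{\alpha\in F}\delta_\alpha\otimes\eps e^{-\eps h}1_{\{h\ge\ell_\alpha\}}\,dh.$$
Thus $\alpha$ has probability $w_\alpha/w(F)$, and $s:=h-\ell_\alpha$ is an independent exponential variable with mean $1/\eps$. Lemma~\ref{lemG}(iii) implies
\begin{equation}\label{in}
\EE M_A^{\rm in}\le C(A)\qquad\text{for all }A\ge1.
\end{equation}
If $T$ is large, then the permanent segment contributes at most $R^{-2}/2$ to any $M_R(\alpha)$. This follows from \eqref{perm} and Lemma~\ref{lemG}(iii). By \eqref{in} with $A=R$ and Lemma~\ref{lemF} with small $\zeta$, we can therefore choose $T$ and $F$ so that
\begin{equation}\label{out}
\PP(M_R^{\rm out}>R^{-2})\le\eps^2.
\end{equation}

\emph{(B) An auxiliary solution.} Let $F^h:=\{\alpha\in F:\ell_\alpha\le h\}$ and $g^h:=\max_{\alpha\in F^h}g_\alpha$. Let $\kappa$ be a function with compact support and $0\le\kappa\le e^{ap(1-h)}$. Define $\tilde u$ by
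$$\tilde u_t-\Delta\tilde u=\max(g^h,\tilde u^p-\kappa),\qquad\tilde u=0\ \text{ for large }-t.$$
By comparison, $Gg^h\le\tilde u\le u$. Since $F$ is finite and $W^p\in L^2$, we may multiply the equation by $\tilde u_t$ and integrate. Assumption \eqref{A2} gives $E(\tilde u(0))\ge0$. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{energy}
\iint\tilde u_t^2\le\iint\kappa^2+\sum_{\alpha\in F^h}\cE(\alpha,h),\qquad\cE(\alpha,h):=\iint(g_\alpha-\tilde u^p)_+^2.
\end{equation}

Fix $\alpha\in F^h$ and normalize $b_\alpha$. Set $\bar u:=\min(u,C_0W)$ and $\omega:=W^{p-2}(\bar u-\tilde u)_+1_{I_\alpha}$. Then $\omega\le CW^{p-1}$ and
$$\cE(\alpha,h)\le C\iint W^p\min(u-Gg_\alpha,W)\,\omega.$$
In particular, $\cE\le C$ by \eqref{m}. Apply \eqref{WH} to $\min(u-Gg_\alpha,1)$ on unit time intervals, and use \eqref{m} again. On the last three intervals we use the trivial bound instead. For all $A\ge1$ and $\nu\ge0$ we get
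\begin{equation}\label{E1}
\cE(\alpha,h)\le C\nu+CA^{-4}+C(A)\sup_{t\in I_\alpha}\|(\omega-\nu)_+\|_{L^{n+1}(B_A\times(t-1,t))}.
\end{equation}

Assume $M_R^{\rm out}(\alpha)\le R^{-2}$, let $t\in I_\alpha$, and set $H:=u-\tilde u$. The function $H_t-\Delta H$ lies between $0$ and $\min(u^p,pu^{p-1}H+\kappa)$, and it vanishes on $\cC_\beta$ for $\beta\in F^h$. Let $\sigma:=C(e^{-s}+R^{-1/2})^a$ with $C$ large. Then $\kappa\le\sigma^p$. Any core point of $Q_{\sqrt R}(0,t)$ with $u>\sigma$ belongs to some $\cC_\beta$ with $r_\beta\le\min(e^s,\sqrt R)$. By \eqref{core}, those with $\beta\notin F$ contribute at most $CR\,M_R^{\rm out}(\alpha)$ to $\iint u^{pq}$. Lemma~\ref{lemH}(i) yields
\begin{equation}\label{H}
u-\tilde u\le C(e^{-s}+R^{-1/2})u^{1-\theta}+Gg_1\ \text{ in }Q_{\sqrt R/2}(0,t),\qquad\|g_1\|_q^q\le C/R.
\end{equation}
We have $\bar u-\tilde u\le\bar uH/u$ and $\theta\le p-1$. Therefore $\omega\le C(e^{-s}+R^{-1/2})+W^{p-2}Gg_1$ in this cylinder. Moreover $\omega\le C$, and $Gg_1\to0$ in $L^1_{\rm loc}$ as $R\to\infty$. By \eqref{E1}, we can choose $R(\eps)$ so that
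\begin{equation}\label{E2}
\cE(\alpha,h)\le Ce^{-s}+\eps^2\qquad\text{whenever }M_R^{\rm out}(\alpha)\le R^{-2}.
\end{equation}
In particular $\EE\cE\le C\eps$. These bounds are uniform in $\kappa$.

\emph{(C) Most blocks are spreading bubbles.} We claim that, for all $A\ge1$ and $\delta>0$, the following holds with probability tending to one as $\eps\to0$:
\begin{equation}\label{quiet}
\text{$\alpha$ is a segment, its tube is defined on $I_\alpha^A$, and $D(b(t),t)\le\delta$ there.}
\end{equation}
Take $\kappa=0$. For $j=1,2,\dots$, let $\mathcal D_j(\alpha,h)$ be the integral of $\tilde u_t^2$ over
$$\bigl(B_{jr_\alpha}(x_\alpha)\times I_\alpha^j\bigr)\cap\{1/j\le r_\alpha^a\tilde u\le j\}.$$
By Lemma~\ref{lemG}(i), these sets have overlap at most $C(j)$. So \eqref{energy} gives $\EE\mathcal D_j\le C(j)\eps$.

Suppose that the claim fails. By Markov's inequality, \eqref{in} and \eqref{out}, we find $\eps_k\to0$ and pairs $(\alpha_k,h_k)$ violating \eqref{quiet} such that $s_k\to\infty$, $M_{R_k}^{\rm out}(\alpha_k)\le R_k^{-2}$ and, for every $j$,
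$$\sup_kM_j(\alpha_k)<\infty,\qquad\mathcal D_j(\alpha_k,h_k)\to0.$$
If $\alpha_k$ is a cell, let $t_k:=\sup I_{\alpha_k}$. Otherwise choose $t_k\in I_{\alpha_k}$ so that \eqref{quiet} fails on $[t_k-A^2r_{\alpha_k}^2,t_k]$. Let $U$ be the limit given by Lemma~\ref{lemR}. It is nonzero, because blocks contain significant points. By \eqref{H}, the functions $\tilde u_k$ also converge to $U$. Since $\mathcal D_j\to0$, all truncations of $U$ are independent of time. Hence $U$ is a bubble $W_b$.

It follows that, on any bounded interval of nonpositive times, $u_k$ has a tube which converges to $b$ and on which $D\to0$. For segments this contradicts the choice of $t_k$. For cells, the limit $b'$ of the marked points satisfies $\int W_{b'}^pW_b\ge\eta$, so $d(b',b)<d_0$. The marked points are then covered, which is also a contradiction. This proves the claim.

If $D\to0$ on $I_\alpha^{2R_0}$, then the values of $u$ on the set $S$ in \eqref{iota} tend to infinity. By \eqref{core}, $\iota_\alpha\le o(1)M_{3R_0}(\alpha)$, so $\iota_\alpha\to0$ in probability. A segment satisfying \eqref{quiet} with $\delta<\delta_0$ is complete. If also $\iota_\alpha<1$, then $\diam b(I_\alpha)\ge1$. For large $A$, it has a preceding segment $\alpha^-$ on its tube, with $b_{\alpha^-}=b(\inf I_\alpha)$ and $k_3(\alpha,\alpha^-)\ge c$.

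By Lemma~\ref{lemB}(c), \eqref{out} and a diagonal argument, there are sets $F^\circ\subset F$ with $\PP(\alpha\in F^\circ)\to1$ and the following two properties. First, for any fixed $A$ and $\delta$, \eqref{quiet} holds for all $\alpha\in F^\circ$ once $\eps$ is small. Second,
\begin{equation}\label{spread}
\alpha^-\in F,\qquad c\le\ell_\alpha-\ell_{\alpha^-}\le1\qquad\text{for all }\alpha\in F^\circ.
\end{equation}
By Lemma~\ref{lemB}(a), the normalized lengths of $I_\alpha$ and $I_{\alpha^-}$ tend to infinity uniformly on $F^\circ$.

If $\alpha\in F^\circ\cap F^h$, then $\alpha^-\in F^h$. For any $\kappa$ we thus have $\tilde u\ge G\max(g_\alpha,g_{\alpha^-})\ge W_{b(t)}-o(1)$ for $t\in I_\alpha$, locally uniformly in the normalized space variable. Hence \eqref{E1} gives $\cE(\alpha,h)=o(1)$, uniformly in $h$ and $\kappa$. We combine this with \eqref{out} and \eqref{E2}, and recall that the density of $s$ is at most $\eps$. For any choice of the functions $\kappa=\kappa^h$, we obtain
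\begin{equation}\label{small}
\EE\cE=o(\eps)\qquad\text{as }\eps\to0.
\end{equation}

\emph{(D) A lower bound.} By \eqref{in} and \eqref{out}, there is a set $F'\subset F^\circ$ with $w(F')\ge w(F)/2$ on which $M_j\le C(j)$ for all integers $j\le R$. Let
$$P^h:=\{\alpha\in F':\ell_{\alpha^-}\le h<\ell_\alpha\}.$$
These are bubbles which leave the family $F^h$ by spreading. We show that each of them can be made to release a fixed amount of energy.

For $\alpha\in P^h$, normalize $b_{\alpha^-}$ and shift $\inf I_\alpha$ to $0$. Fix $A$. For small $\eps$, the cylinders given by $B_A\times(-A^2,A^2)$ in these variables are disjoint for different $\alpha\in P^h$. Indeed, their scales are comparable, the segments are long, and distinct tubes move infinitely far apart as $D\to0$. Let $\kappa^h$ be the sum over $\alpha\in P^h$ of the corresponding rescalings of $\kappa_01_{B_1\times(0,1)}$, where $\kappa_0\in(0,1)$ will be fixed below.

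Take any sequence $\eps\to0$, $h$, $\alpha\in P^h$, and use the variables just described. By Lemma~\ref{lemB}(a), $u\to W$ in $L^p_{\rm loc}(\R^{n+1})$. We also have $g^h\to W^p1_{\{t<0\}}$ in $L^1_{\rm loc}$. To see this, recall that $\alpha^-\in F^h$ and $\alpha\notin F^h$, and consider the other blocks $\beta$ whose intervals meet a fixed bounded interval $J$. Those with $\max(r_\beta,|x_\beta|)>j$ satisfy $W_{b_\beta}\le Cj^{-a}$ in $B_{j/2}$. The remaining ones have $r_\beta\to0$ by \eqref{quiet}, so that
$$\sum\int_J\int g_\beta\le C\sum r_\beta^a|I_\beta\cap J|\le o(1)M_{Cj}(\alpha)\to0$$
for each fixed large $j$.

The functions $\tilde u_t-\Delta\tilde u$ are bounded in $L^1_{\rm loc}$, and $Gg^h\le\tilde u\le u$. Hence a subsequence of $\tilde u$ converges in $L^p_{\rm loc}$ to the solution $\tilde W\le W$ of
$$\tilde W=W\ \text{ for }t\le0,\qquad\tilde W_t-\Delta\tilde W=(\tilde W^p-\kappa_01_{B_1\times(0,1)})_+\ \text{ for }t>0.$$
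Let $y:=\int(W-\tilde W)Y$. Then $0<y(1)\le C\kappa_0$, and
$$y'\ge\bigl(\mu-C\|W-\tilde W\|_\infty^{p-1}\bigr)y\qquad\text{for }t>1.$$
The difference $W-\tilde W$ lies between $0$ and $W$ and is uniformly Lipschitz in $x$. So it is uniformly small when $y$ is small. Thus $y'\ge\mu y/2$ as long as $y\le y_0$, where $y_0=y_0(n)>0$. For small $\kappa_0$,
$$\iint\tilde W_t^2\ge\int_1^\infty(y')^2\,dt\ge\mu y_0^2/8=:4c_2.$$

Fix such a $\kappa_0$ with $\kappa_0^2|B_1|\le c_2$. Then fix $A$ so that the integral of $\tilde W_t^2$ over $B_A\times(0,A^2)$ exceeds $3c_2$. By lower semicontinuity, for small $\eps$ each of the disjoint cylinders contributes at least $2c_2$ to $\iint\tilde u_t^2$. Now \eqref{energy} gives
$$c_2\,\#P^h\le\sum_{\alpha\in F^h}\cE(\alpha,h).$$
We integrate against $\eps e^{-\eps h}dh$ and use \eqref{spread}. This yields $\EE\cE\ge c\eps$, which contradicts \eqref{small}.

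\medskip
{\bf Step 8: Conclusion.}
By Step~7 and forward uniqueness, we may assume $\cV=\emptyset$. The core is nonempty, since otherwise Lemma~\ref{lemH}(i) with $H=u$, $\sigma=0$ and $R\to\infty$ would give $u=0$. So there is a permanent segment, which we normalize. Lemma~\ref{lemH}(iii) gives $u\le C_0W$.

We can now use \eqref{mod} and \eqref{K} with $v=u$ and $\phi=0$:
$$K'\ge c\|\nabla f\|_2^2,\qquad|\hat b'|\le C\|\nabla f\|_2^2,\qquad t\le0.$$
Since $K$ is bounded, $\|\nabla f\|_2\to0$ along a sequence $t\to-\infty$. By domination, $\|f\|_2\to0$ along this sequence. Thus $K(-\infty)=0$ and $K\ge0$. It follows that $K+\|f\|_2^2=2y^2\le CK'$, and hence
$$\int_{-\infty}^t(\|f\|_2^2+|\hat b'|)\le CK(t)\le Ce^{ct}.$$
Normalize the limit $\hat b(-\infty)$ and set $z:=u-W$. By parabolic smoothing, $\|z\|_2+\|z\|_\infty=O(e^{\nu t})$ for some $\nu>0$.

We have $z_t=\cL z+O(|z|^p)$. The component of $z$ orthogonal to $Y$ is therefore $O(e^{p\nu t})$ in $L^2$. If $p\nu\ne\mu$, the component along $Y$ is $\vartheta e^{\mu t}+O(e^{p\nu t})$ for some $\vartheta\in\R$. After finitely many repetitions we get
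$$u(t)=W+\vartheta e^{\mu t}Y+o(e^{\mu t})\quad\text{in }L^2,\qquad t\to-\infty.$$
By \eqref{A3}, $\vartheta\le0$.

The number $\vartheta$ determines $u$. Indeed, the difference $\tilde z$ of two such solutions with the same $\vartheta$ satisfies $\frac d{dt}\|\tilde z\|_2\le(\mu+Ce^{ct})\|\tilde z\|_2$ and $\|\tilde z\|_2=o(e^{\mu t})$, so $\tilde z=0$. If $\vartheta=0$, then $u=W$. All solutions with $\vartheta<0$ are time translates of one another. By Remark~\ref{rem}(i), the preceding arguments also apply to $W^-$, which is therefore one of them. This concludes the proof.\qed

\section{Proof of Theorem~\ref{thm3}}

Assume that the estimate fails. After rescaling and translating, we find global solutions $u_k$, defined for $t\ge-T_k$, such that
$$\|u_k(-T_k)\|_\infty\to0,\qquad u_k\le1\ \text{ for }t\le0,\qquad u_k(0,0)\to1.$$
Comparison with spatially constant solutions gives $T_k\to\infty$. A subsequence converges locally uniformly to an ancient solution $U\le1$ with $U(0,0)=1$. By Remark~\ref{rem}, $U$ is admissible. The solution $W^-$ lies strictly below $W$: the argument at the end of Step~8, applied to $(W^--W)_+$, gives $W^-\le W$, and the strong maximum principle applies. So $W^-$ does not attain its supremum. Theorem~\ref{thm2} therefore gives $U=W$.

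Fix a small $\delta\in(0,\delta_0)$. Let $b_k(t)=(\xi_k(t),\lambda_k(t))$ be the curve of critical points of $\cU$ for $u_k$ with $b_k(0)\to b_0$. Follow it backward until the first time $t_k$ at which
$$D(b_k(t_k),t_k)=\delta\qquad\text{or}\qquad d(b_k(t_k),b_0)=1.$$
Such a time exists, and $t_k+T_k\to\infty$, because $u_k$ stays uniformly small for a long time after $-T_k$. Since $u_k\to W$, we also have $t_k\to-\infty$.

The proof of Lemma~\ref{lemB}(c) uses only the restriction of the solution to $I$, so it applies with $I=[t_k,0]$. Here $\iota=0$, since $u_k\le1$. If $d(b_k(t_k),b_0)=1$ and $\delta$ is small, we obtain $\lambda_k(t_k)\le e^{-c}$. The bubble $W_{b_k(t_k)}$ then has maximum at least $e^{ac}>1$. For small $\delta$ this is incompatible with $u_k\le1$ and $D\le\delta$. Hence $D(b_k(t_k),t_k)=\delta$.

A subsequence of $u_k(\cdot,\cdot+t_k)$ converges to a bounded entire solution $\tilde U$. For every $t\ge0$, this solution satisfies $D(b,t)\le\delta$ for some $b$ with $d(b,b_0)\le1$. So it does not tend to zero as $t\to\infty$. By Theorem~\ref{thm1}, $\tilde U$ is a bubble $W_{b'}$. The only critical point of $\cU(\cdot,0)$ with $D\le\delta_0$ is then $b'$, where $D=0$. But any limit of $b_k(t_k)$ is a critical point with $D=\delta$. This contradiction proves the theorem.\qed

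\end{document}
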